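\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}
\newcommand{\kk}{\mathrm{k}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\LL}{\mathcal L}
\newcommand{\UU}{\mathcal U}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\CC}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\title{Stationary measures on projective spaces\\ without moment or gap assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

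\begin{document}
\maketitle

\begin{abstract}
We classify the stationary probability measures on $\PP(V)$ for an arbitrary probability measure $\mu$ on $\GL(V)$, where $V$ is a finite dimensional vector space over any local field. We assume no moment, no irreducibility and no gap between Lyapunov exponents. After inducing the walk on a subgroup of finite index, the ergodic stationary measures correspond to the minimal subsets of the projective spaces of at most $\dim V$ canonical subquotients of $V$. In particular, an ergodic stationary measure is determined by its support. This extends a theorem of Aoun and Guivarc'h, which requires a first moment and a simple top exponent, and the classification of Aoun and Sert, which requires a first moment and an Archimedean field. In characteristic zero, we also show that under an exponential moment every ergodic stationary measure without atoms is H\"older regular, and we find the sharp order of logarithmic regularity under polynomial moments.
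\end{abstract}

\noindent\textbf{\textit{Keywords:}} Random matrix products, Stationary measures, Minimal sets, Heavy tails, H\"older regularity

\smallskip
\noindent\textbf{\textit{MSC2020:}} 37H15, 60B15, 60J05

\tableofcontents

\section{Introduction}

A probability measure $\mu$ on $\GL(V)$ defines a Markov chain on the projective space $\PP(V)$, and the stationary measures of this chain govern the products of independent matrices of law $\mu$. When the support of $\mu$ generates a strongly irreducible and proximal (i-p) semigroup, there is only one stationary measure \cite{F,GR1}. For semisimple actions over $\R$, the stationary measures were classified by Guivarc'h--Raugi \cite{GR2} and Benoist--Quint \cite{BQ}. These results need no moment assumption.

Outside the semisimple case, the general theory has relied on Lyapunov exponents, hence on a first moment, since the work of Furstenberg and Kifer \cite{FK}. Aoun and Guivarc'h \cite{AG} proved, over any local field, that if $\lambda_1>\lambda_2$ then exactly one stationary measure avoids the largest invariant subspace of slow growth. They also described its support and proved that it is H\"older regular under an exponential moment. Related cases are treated in \cite{BP,BB}, and further limit theorems when $\lambda_1>\lambda_2$ are in \cite{BM}. Aoun and Sert \cite{AS1,AS2} then removed the gap assumption and classified all the stationary measures, when $\mu$ has a first moment and the field is $\R$ or $\mathbb C$. They point out that the semisimplicity theorem on which this rests is false over non-Archimedean fields.

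In this article we remove the two remaining restrictions. Lyapunov exponents are replaced by a direct comparison between the norm of the random product on an invariant subspace and its norm on a composition factor of $V$. The same approach gives the regularity of the ergodic stationary measures, with sharp moment conditions and without large deviation estimates.

The paper is organized as follows.
\begin{itemize}
\item Section \ref{s:results} contains the statements, the comparison with earlier work, and examples showing that the results are sharp.
\item Section \ref{s:prelim} collects some standard tools.
\item In Section \ref{s:nondeg}, we study what the existence of a non degenerate stationary measure imposes on the random walk.
\item In Section \ref{s:class}, we prove the classification (Theorems \ref{main} and \ref{structure}) and its corollaries.
\item In Section \ref{s:reg}, we prove the regularity result (Theorem \ref{regularity}).
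\end{itemize}

\section{Statement of the results}\label{s:results}

\subsection{Classification of the stationary measures}

Let $\kk$ be a local field of any characteristic, $V$ a finite dimensional $\kk$-vector space and $\mu$ a Borel probability measure on $\GL(V)$. Let $X_1,X_2,\dots$ be independent with law $\mu$, and put
$$L_n=X_n\cdots X_1,\qquad R_n=X_1\cdots X_n,\qquad L_0=R_0=1.$$
A \emph{stationary measure} is a probability measure $\nu$ with $\mu*\nu=\nu$. It is \emph{ergodic} if it is extremal among stationary measures. A measure on a projective space is \emph{non degenerate} if it vanishes on all proper projective subspaces. We write $[W]$ for the projective space of a subspace $W$.

Let $T$ be the semigroup generated by $\Supp(\mu)$ and the identity. Its Zariski closure $H$ in $\GL(V)$ is a group, with identity component $H^0$. A \emph{module} is a finite dimensional rational representation of $H$. Thus submodules are the $T$-invariant subspaces. We write $\|g\|_E$ for the operator norm of $g$ on a module $E$. The notation $\|g\|_E\asymp\|g\|_{E'}$ means that the ratio stays between two positive constants as $g$ runs over $T$. A \emph{minimal subset} of a $T$-space $Y$ is a non empty $T$-invariant subset, closed in $Y$, which is minimal for these properties. A family of non negative random variables $(Y_i)$ is \emph{tight} if $\sup_i\p(Y_i>M)\to0$ as $M\to\infty$.

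We call $\mu$ \emph{connected} if $H=H^0$. This is only a normalization. Indeed, let $\mu_0$ be the law of $L_n$ at its first return to $H^0$. Then $\mu_0$ is connected, the finite group $H/H^0$ permutes the ergodic $\mu_0$-stationary measures, and the ergodic $\mu$-stationary measures are exactly the averages over the orbits of this action (Lemma \ref{induction}).

\begin{defi}
Let $S$ be a composition factor of $V$. For a submodule $W\subset V$, consider the sequence
$$\|L_n\|_W\,/\,\|L_n\|_S,\qquad n\geq0.$$
Let $\UU_S$ be the largest submodule for which this sequence is tight, and $\LL_S\subset\UU_S$ the largest one for which it tends to $0$ in probability. Both exist, since these properties pass to finite sums of submodules. We set
$$O_S=[\UU_S]\setminus[\LL_S],\qquad E_S=\UU_S/\LL_S.$$
The non empty sets $O_S$ are called the \emph{strata} of $\mu$. There are at most $\dim V$ of them.
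\end{defi}

\begin{theo}\label{main}
Let $\mu$ be any connected probability measure on $\GL(V)$.
\begin{enumerate}
\item[a)] Two strata are equal or disjoint. Every ergodic stationary measure on $\PP(V)$ is carried by a stratum.
\item[b)] For every stratum, the projection $O_S\to\PP(E_S)$ induces a bijection between the stationary measures on $O_S$ and those on $\PP(E_S)$.
\item[c)] In each of the spaces $O_S$ and $\PP(E_S)$, the support of an ergodic stationary measure is minimal, and every minimal subset carries exactly one stationary measure.
\item[d)] For every $\xi\in O_S$, the means $\frac1n\sum_{j<n}\mu^{*j}*\delta_\xi$ converge to a stationary measure on $O_S$.
\end{enumerate}
In particular, there is a canonical bijection
$$\{\text{ergodic stationary measures on }\PP(V)\}\ \simeq\ \bigsqcup_{\text{strata }O_S}\{\text{minimal subsets of }\PP(E_S)\}.$$
\end{theo}

\subsection{The geometry of an ergodic measure and some consequences}

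The strata are defined by conditions in probability. On the span of an ergodic measure, these conditions improve to almost sure and even deterministic ones.

\begin{theo}\label{structure}
Let $\mu$ be connected and $\nu$ an ergodic stationary measure on $\PP(V)$. Let $U$ be the submodule spanned by its support, $S$ any simple quotient of $U$, and $L=U\cap\LL_S$. Then $L$ does not depend on $S$, and the following hold.
\begin{enumerate}
\item[a)] The measure $\nu$ is non degenerate on $[U]$ and is carried by $O_S$. Almost surely,
$$\sup_n\frac{\|R_n\|_U}{\|R_n\|_S}<\infty\qquad\text{and}\qquad\frac{\|R_n\|_L}{\|R_n\|_S}\longrightarrow0.$$
\item[b)] One has $\|g\|_E\asymp\|g\|_S$ for every non zero submodule or quotient $E$ of $U/L$.
\item[c)] There are $r\geq1$ and an orbit in $\PP(\kk^r)$ of a compact subgroup of $\PGL_r(\kk)$, with invariant probability measure $\eta$, such that almost surely $R_n\nu$ converges to the image of $\eta$ under a random linear embedding $\kk^r\to U$.
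\item[d)] If $\kk$ is Archimedean, then $U/L$ is semisimple and $L$ is the intersection of the maximal submodules of $U$.
\end{enumerate}
\end{theo}

The next two corollaries hold for every $\mu$, connected or not.

\begin{coro}\label{support}
Two ergodic stationary measures on $\PP(V)$ with the same support are equal. In particular, every minimal subset of $\PP(V)$ carries exactly one stationary measure.
\end{coro}

\begin{coro}\label{homogeneous}
Let $\kk=\R$. For every Zariski closed subgroup $Q$ of $H$, the space $H/Q$ carries at most one stationary measure. There is a trigonalizable Zariski closed subgroup $Q_\mu$, unique up to conjugacy, such that $H/Q$ carries one if and only if $Q$ contains a conjugate of $Q_\mu$.
\end{coro}

When Lyapunov exponents are available, the classification can be expressed through them. We say that $\mu$ has a first moment on $E$ if $\E\log^+\|X_1^{\pm1}\|_E<\infty$, and we then write $\lambda(E)$ for the top exponent, with $\lambda(\{0\})=-\infty$. In that case Furstenberg and Kifer \cite[Lemma 3.7 and Theorem 3.9]{FK} provide submodules $E=V_0\supsetneq\dots\supsetneq V_m=\{0\}$ and numbers $\beta_0>\dots>\beta_{m-1}$ such that $\frac1n\log\|L_nx\|\to\beta_i$ almost surely, for every $x\in V_i\setminus V_{i+1}$ and also for every non zero $x\in V_i/V_{i+1}$.

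\begin{coro}\label{firstmoment}
Let $\kk$ be any local field. Assume that $\mu$ is connected and has a first moment on every composition factor of $V$. Let $(V_i)$ be the Furstenberg--Kifer filtration of the largest submodule of $V$ on which $\mu$ has a first moment. Then every ergodic stationary measure on $\PP(V)$ is carried by some $[V_i]\setminus[V_{i+1}]$. Those carried by this set correspond bijectively, through the support of their projection, to the minimal subsets of $\PP(V_i/V_{i+1})$.
\end{coro}

\begin{remark}
\begin{enumerate}
\item Suppose that $\mu$ has a first moment on $V$ and that $\lambda_1>\lambda_2$. Any two trajectories in $\PP(V/V_1)$ are then asymptotic, so this space has only one stationary measure. The case $i=0$ of Corollary \ref{firstmoment} becomes the existence and uniqueness statement of \cite[Theorem 2.4]{AG}. Parts a) and c) of Theorem \ref{structure} extend the non degeneracy and boundary statements of that theorem.
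\item Under a first moment and over an Archimedean field, Corollary \ref{firstmoment} and Theorem \ref{structure} d) follow from \cite[Theorems 1.1 and 1.3]{AS2}. Under a first moment, the uniqueness in Corollary \ref{homogeneous} is \cite[Corollary 1.6]{AS2}.
\item Several ingredients come from earlier work. The study of the limit points of $R_n$ through the martingale $R_n\nu$ is due to Furstenberg and Guivarc'h--Raugi. Deducing semisimplicity from the compactness of the stabilizer of the limit measure is the idea of \cite{AS2}, where it is combined with a recurrence theorem for Birkhoff sums. Equicontinuity is used as in \cite{BQ}, and contraction along the fibers as in \cite{AG,AS1}. What replaces the moment assumption is Proposition \ref{absorbing}, in which one fixed limit point is tested against the random ones, together with the maximum principle of Proposition \ref{lower}.
\end{enumerate}
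\end{remark}

\subsection{Regularity of the stationary measures}

Let $\delta$ be the Fubini--Study distance and put $N_E(g)=\log(\|g\|_E\|g^{-1}\|_E)$. A \emph{gauge} is a continuous non decreasing function $\psi:[0,\infty)\to[1,\infty)$ with $\psi(0)=1$ and $\psi(s+t)\leq\psi(s)\psi(t)$. The main examples are $e^{st}$ and $(1+t)^s$ for $s>0$. Recall that $\nu$ is a \emph{$\mu$-boundary} if $R_n\nu$ converges almost surely to a Dirac mass.

\begin{theo}\label{regularity}
Keep the notation of Theorem \ref{structure}. Suppose that $\kk$ has characteristic zero, or that $\nu$ is a $\mu$-boundary. Let $\psi$ be a gauge, and assume one of the following:
\begin{enumerate}
\item[(i)] $\int N_U\,\psi(N_U)\,d\mu<\infty$;
\item[(ii)] $\int\psi(N_U)\,d\mu<\infty$ and $L=\{0\}$ (which holds if $U$ is semisimple).
\end{enumerate}
Then there is $\alpha>0$ such that
$$\sup_{f\in U^*\setminus\{0\}}\int\psi\Big(\alpha\,\big|\log\delta(\xi,[\ker f])\big|\Big)\,d\nu(\xi)<\infty.$$
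\end{theo}

Here $\delta([x],[\ker f])=|f(x)|/(\|f\|\|x\|)$. Thus, for every $s>0$, the functions $|\log\delta(\cdot,[\ker f])|$ are bounded in $\mathrm L^s(\nu)$ if $N_U\in\mathrm L^{s+1}(\mu)$, and $N_U\in\mathrm L^s(\mu)$ is enough when $L=\{0\}$. Both exponents are optimal.

\begin{coro}\label{holder}
Suppose that $\kk$ has characteristic zero and that $\int e^{sN_V}d\mu<\infty$ for some $s>0$. Let $\nu$ be any ergodic stationary measure on $\PP(V)$.
\begin{enumerate}
\item If $\nu$ has no atom, there are $C,\alpha>0$ such that every ball of radius $\epsilon$ has measure at most $C\epsilon^\alpha$.
\item If $\mu$ is connected, then for every $m\geq1$ there are $C,\alpha>0$ such that
$$\nu\big\{[x]:|f(x)|\leq\epsilon\|x\|^m\big\}\leq C\epsilon^\alpha\qquad(\epsilon>0)$$
for every homogeneous polynomial $f$ of degree $m$ with $\max_{[x]\in\Supp(\nu)}|f(x)|/\|x\|^m=1$.
\end{enumerate}
\end{coro}

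\begin{remark}
H\"older regularity is due to Guivarc'h \cite{Gu} in the i-p case, and is \cite[Theorem 2.12]{AG} for the measure attached to a simple top exponent. Related non concentration estimates for the law of the product are in \cite{HS}. In the i-p case, (ii) with $\psi(t)=(1+t)^s$ is a theorem of P\'eneau \cite{Pe}, proved with the pivoting technique of Gou\"ezel \cite{Go}. Our proof also rests on the alignment of matrices, but uses a renewal argument in place of pivots. The general theorems of \cite{GKM,Mo} bound the measure of balls when there is no invariant measure, a condition that reducible actions often violate.
\end{remark}

\subsection{Guiding examples}

\begin{enumerate}
\item \textbf{Diagonal matrices.} Let $X_1=\mathrm{diag}(e^Z,1)$, with $Z$ symmetric and not identically zero. The strata are the two coordinate points. So the strata need not cover $\PP(V)$, and they need not come from a filtration.

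\item \textbf{Translations of $\mathbb Q_2$.} Let $\mu$ be the Dirac mass at $x\mapsto x+1$. The only stratum is the whole projective line. Its minimal subsets are $\{\infty\}$ and the cosets of $\Z_2$. For the Haar measure on a coset, $U=V$ and $L=\{0\}$. Hence Theorem \ref{structure} d) needs an Archimedean field, as observed in \cite{AS2}.

\item \textbf{The real affine group.} The existence of a stationary measure on the affine line is decided by the integral test of Goldie and Maller \cite{GM}, which involves the tails of both coefficients. So Lyapunov exponents cannot describe the strata in general. We do not obtain such a test in higher dimension, where tightness remains the criterion outside the setting of Corollary \ref{firstmoment}.

Consider now the maps $x\mapsto x/2+B_n$, with $B_1\geq1$ non constant and $\E\log B_1<\infty$. Here $N_V(X_1)=2\log B_1+O(1)$. The ergodic measure $\nu$ on the line is the law of $Z=\sum_{n\geq0}2^{-n}B_{n+1}$, and $\delta(Z,\infty)\leq1/Z$. By independence,
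$$\p(\log Z>t)\geq\tfrac12\min\Big(1,\sum_{n\geq0}\p(\log B_1>t+n\log2)\Big).$$
Hence $|\log\delta(\cdot,\infty)|\in\mathrm L^s(\nu)$ forces $N_V\in\mathrm L^{s+1}(\mu)$, and (i) is sharp.

\item \textbf{An irreducible walk.} Let $X_1\in\GL_2(\R)$ be, with equal probabilities, a fixed rotation of infinite order or $\mathrm{diag}(e^Z,1)$, with $Z>0$ random. Let $\nu$ be stationary and choose $M$ with $\nu\{|x_2|\leq M|x_1|\}\geq\frac12$. Stationarity gives $\nu\{\delta(\cdot,[e_1])\leq Me^{-t}\}\geq\frac14\p(Z\geq t)$, so (ii) is sharp.

\item \textbf{Positive characteristic.} Over $\mathbb F_2((t))$, let $\mu$ be the Dirac mass at $x\mapsto(1+t)x$. The Haar measure $\nu$ on the closure of $(1+t)^{\Z}$ is ergodic and has no atom. Since $(1+t)^{2^n}=1+t^{2^n}$, the closed ball of center $1$ and radius $|t|^{2^n}$ has measure at least $2^{-n}$. So $\log\delta(\cdot,1)$ is not even integrable. The assumption on the characteristic in Theorem \ref{regularity} cannot be dropped.
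\end{enumerate}

\section{Preliminaries}\label{s:prelim}

\subsection{Linear algebra}

We use Euclidean, Hermitian or supremum norms, according to $\kk$, and the induced norms on subspaces, quotients and exterior powers. Every non zero vector or linear map then has a multiple of norm one. The distance $\delta([x],[y])=\|x\wedge y\|/(\|x\|\|y\|)$ satisfies
\begin{equation}\label{dist}
\delta([x],[y])\leq\frac{\|x-y\|}{\|x\|},\qquad\delta([x],[W])=\frac{\|x+W\|}{\|x\|},
\end{equation}
where $\|x+W\|$ is the quotient norm \cite[Lemma 3.6]{AG}. For composable non zero linear maps, put
$$a(u,v)=\frac{\|uv\|}{\|u\|\,\|v\|}\in[0,1].$$
The letter $C$ denotes constants which may change from line to line.

A \emph{limit point} of a sequence $(g_n)$ of automorphisms is a non zero limit of $c_jg_{n_j}$, with $c_j\in\kk$ and $n_j\to\infty$. Every subsequence has one. If $\nu$ is non degenerate on $\PP(U)$ and $u$ is a non zero linear map on $U$, the image measure $u\nu$ is well defined. It is non degenerate on $[\mathrm{Im}\,u]$, so it determines $\mathrm{Im}\,u$. By dominated convergence, it depends continuously on $u\neq0$.

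\subsection{Stationary measures}

We use freely the ergodic decomposition, and the fact that weak limits of Ces\`aro means of $(\mu^{*n}*\rho)$ are stationary. The image of a connected measure in a module is connected, so results stated for $V$ apply to any module.

\begin{lemma}\label{induction}
Let $\tau=\inf\{n\geq1:L_n\in H^0\}$ and let $\mu_0$ be the law of $L_\tau$.
\begin{enumerate}
\item The support of $\mu_0$ generates a Zariski dense subsemigroup of $H^0$. If $\psi$ is a gauge and $\int\psi(N_V)d\mu<\infty$, then $\int\psi(\alpha N_V)d\mu_0<\infty$ for some $\alpha>0$.
\item Let $Y$ be $\PP(V)$ or a homogeneous space of $H$. The group $H/H^0$ acts affinely on the $\mu_0$-stationary measures on $Y$, and the fixed points are the $\mu$-stationary measures. The ergodic $\mu$-stationary measures are the averages over the orbits of the ergodic $\mu_0$-stationary ones.
\end{enumerate}
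\end{lemma}

\begin{proof}
1. Cutting a word at its returns to $H^0$ shows that the semigroup associated with $\mu_0$ contains $T\cap H^0$, which is Zariski dense in $H^0$. Given $\epsilon>0$, for small $\alpha$ we have $\int_c\psi(\alpha N_V)d\mu\leq(1+\epsilon)\mu(c)$ for every coset $c$ of $H^0$. The time $\tau$ depends only on the cosets of the $X_i$, and $N_V$ is subadditive. Hence $\E\psi(\alpha N_V(L_\tau))\leq\E(1+\epsilon)^\tau$. This is finite for small $\epsilon$, as $\tau$ is a return time of a finite irreducible chain.

2. Consider the walk on $H/H^0\times Y$. The normalized restriction to $\{H^0\}\times Y$ is an affine bijection from its stationary measures onto the $\mu_0$-stationary measures on $Y$. This is the usual correspondence for an induced chain, whose inverse is given by Kac's formula. Right translations on the first factor commute with the walk, and they define the action. The measures that they fix are the products of the uniform measure with a $\mu$-stationary measure on $Y$.

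Averaging a $\mu_0$-ergodic decomposition over $H/H^0$ shows that every ergodic $\mu$-stationary measure is an orbit average. Conversely, a $\mu_0$-stationary measure which is absolutely continuous with respect to an orbit average is a combination of the members of the orbit. If it is fixed, the weights are equal. So orbit averages are ergodic.
\end{proof}

Since $(1+t)\psi(t)$ is again a gauge, both moment conditions of Theorem \ref{regularity}, when assumed for $N_V$, pass to $\mu_0$ after rescaling the gauge.

\begin{lemma}[Furstenberg, Guivarc'h--Raugi]\label{classical}
Let $\nu$ be a stationary measure on the projective space of a module.
\begin{enumerate}
\item If $\mu$ is connected and $\nu$ is ergodic, then the support of $\nu$ spans a submodule $U$, and $\nu$ is non degenerate on $[U]$.
\item There is a random probability measure $\nu_\omega$ with $\E\nu_\omega=\nu$ such that, almost surely, $R_ng\nu\to\nu_\omega$ for every $m\geq0$ and $\mu^{*m}$-almost every $g$.
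\end{enumerate}
\end{lemma}

\begin{proof}
1. By \cite[Lemma 4.2]{AG}, among the projective subspaces of positive measure there is one of minimal dimension, say $[U]$, whose orbit under the group generated by $T$ is finite. This finite set is $H$-invariant and $H$ is connected, so $U$ is a submodule. Ergodicity gives $\nu([U])=1$, and minimality gives non degeneracy.

2. This is \cite[Lemma II.2.1]{BL}. Its proof does not depend on the field: for $\varphi$ continuous, $M_n=\int\varphi\,d(R_n\nu)$ is a bounded martingale, so it converges and $\sum_n\E(M_{n+m}-M_n)^2<\infty$.
\end{proof}

\begin{lemma}\label{counting}
Let $m\geq1$ and let $(B_n)_{n\geq0}$ be events, with $B_n$ determined by $X_1,\dots,X_n$. Suppose that on each $B_n$ the conditional probability, given $X_1,\dots,X_n$, that no $B_j$ with $j\geq n+m$ occurs is at least $1/2$. Then $\sum_n\p(B_n)\leq2m$.
\end{lemma}

\begin{proof}
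Put $B_n'=B_n\setminus\bigcup_{j\geq n+m}B_j$. Then $\p(B_n)\leq2\p(B'_n)$, and at most $m$ of the $B_n'$ can occur together.
\end{proof}

\section{Non degenerate stationary measures}\label{s:nondeg}

In this section, $\mu$ is arbitrary, $U$ is a module and $\nu$ is a non degenerate stationary measure on $\PP(U)$. Norms without subscript and limit points refer to $U$. Let $\CC$ be the closure of $\kk T$ in $\mathrm{End}(U)$, and let $\A\supset\CC$ be the algebra spanned by $T$. The elements of $\A$ preserve every submodule. We denote by $L$ the largest submodule of $U$ such that
$$\|R_n\|_L/\|R_n\|\longrightarrow0\quad\text{almost surely}.$$
Clearly $L\neq U$. We shall see that this is the submodule $L$ of Theorem \ref{structure}.

\subsection{Limit points of the right random walk}

\begin{prop}\label{absorbing}
There is $p\in\CC$ of norm one such that, with
$$F=\mathrm{Im}\,p,\qquad r=\dim F,\qquad\eta=p\nu,\qquad\QQ=\overline{\kk\,p\,T}\setminus\{0\},$$
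the following hold.
\begin{enumerate}
\item Every $q\in\QQ$ has image $F$ and satisfies $q\nu=\eta$ and $q\,\CC\subset\QQ\cup\{0\}$.
\item Almost surely, all the limit points $\pi$ of $(R_n)$ satisfy $\pi\nu=\nu_\omega$ and have the same image $F_\omega$, of dimension $r$. For each proper subspace $W$, almost surely $F_\omega\not\subset W$. For each $q\in\QQ$, almost surely $q$ maps $F_\omega$ isomorphically onto $F$, and $\nu_\omega$ to $\eta$.
\item For every $q\in\QQ$, the largest submodule contained in $\ker q$ is $L$.
\item The subspace $F$ generates the module $U$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\omega$ for which Lemma \ref{classical}(2) holds, and a limit point $\pi$ of $(R_n(\omega))$. Then $\pi g\nu=\nu_\omega$ for a set of $g$ whose closure contains $T$. By continuity,
\begin{equation}\label{absorb}
\pi\gamma\nu=\nu_\omega\qquad\text{for every }\gamma\in\CC\text{ with }\pi\gamma\neq0.
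\end{equation}
So all these maps $\pi\gamma$ have the same image $F_\omega$, the span of the support of $\nu_\omega$. If $W$ is a proper subspace, then $\E\nu_\omega([W])=\nu([W])=0$, so that
\begin{equation}\label{avoid}
F_\omega\not\subset W\quad\text{almost surely.}
\end{equation}

Let $r$ be the essential supremum of $\dim F_\omega$. Choose one $\omega_0$ for which \eqref{absorb} holds, $\dim F_{\omega_0}=r$, $F_{\omega_0}\not\subset L$ and $\|R_n\|_L/\|R_n\|\to0$. Let $p$ be a limit point of $(R_n(\omega_0))$ of norm one. Item 1 follows from \eqref{absorb} by continuity.

Fix $q\in\QQ$. By \eqref{avoid} with $W=\ker q$, almost surely $q\pi\neq0$ for every limit point $\pi$. Then $q\pi\in\QQ$, so $qF_\omega=F$ and $q\nu_\omega=\eta$. As $\dim F_\omega\leq r$, this proves item 2.

Since $pL=0$ and $L$ is a submodule, $qL=0$. Conversely, let $W\subset\ker q$ be a submodule. By item 2, almost surely every limit point satisfies $\pi W\subset W\cap F_\omega=\{0\}$. This means that $\|R_n\|_W/\|R_n\|\to0$, so $W\subset L$. Item 3 is proved.

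The submodule $\A F$ is not contained in $L$. So, with positive probability, some limit point $\pi$ does not vanish on it. Then $\pi gp\neq0$ for some $g\in T$, and \eqref{absorb} gives $F_\omega=\mathrm{Im}(\pi gp)\subset\A F$. By \eqref{avoid}, $\A F=U$.
\end{proof}

We keep this notation. The elements of norm one of $\QQ$ form a compact set of surjections $U\to F$. Hence there is $C_0$ such that every $q\in\QQ$ has a right inverse $F\to U$ of norm at most $C_0/\|q\|$. In particular,
\begin{equation}\label{conformal}
\|\Phi\|\,\|q\|\leq C_0\|\Phi q\|\qquad\text{for every }q\in\QQ\text{ and every linear map }\Phi\text{ defined on }F.
\end{equation}

\begin{prop}\label{norms}
\begin{enumerate}
\item Let $U'$ be a finite dimensional normed space. The variables $\sup_na(u,R_n)^{-1}$, for $u\in\mathrm{Hom}(U,U')\setminus\{0\}$, form a tight family.
\item Almost surely, $\sup_n\|R_n\|/\|R_n\|_{U/L}<\infty$.
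\item Every maximal submodule of $U$ contains $L$. Moreover $\|g\|_E\asymp\|g\|_{U/L}$ for every non zero submodule or quotient $E$ of $U/L$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\phi(u)=\inf_n\|uR_n\|/\|R_n\|$. For fixed $u\neq0$, it is almost surely positive, since no limit point has its image in $\ker u$. Given $\epsilon>0$, choose $c_u>0$ with $\p(\phi(u)<2c_u)<\epsilon$. As $\phi$ is $1$-Lipschitz, $\p(\phi(v)<c_u)<\epsilon$ whenever $\|v-u\|<c_u$. Item 1 follows by compactness of the unit sphere. Applying it to the projection $U\to U/L$ gives item 2.

If a maximal submodule $W$ did not contain $L$, we would have $U=W+L$ and $F=pW\subset W$. This contradicts Proposition \ref{absorbing}(4).

Choose finitely many $b_i\in T$ spanning $\A$. By Proposition \ref{absorbing}(3), $\bigcap_i\ker(pb_i)=L$, so
$$\|g\|_{U/L}\leq C\max_i\|pb_ig\|\qquad(g\in T).$$
Each $pb_ig$ belongs to $\QQ$. If $W\supsetneq L$ is a submodule, no element of $\QQ$ vanishes on $W$. By compactness, $\|q\|\leq C\|q\|_W$ on $\QQ$. As $pb_i$ vanishes on $L$, we get $\|pb_ig\|\leq C\|g\|_{W/L}$. If $W$ is a proper submodule containing $L$, no element of $\QQ$ induces zero on $U/W$, because $F\not\subset W$. In the same way, $\|pb_ig\|\leq C\|pb_ig\|_{U/W}\leq C\|g\|_{U/W}$. The opposite inequalities are obvious.
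\end{proof}

\subsection{The compact group}

Let $K$ be the stabilizer of $\eta$ in $\PGL(F)$. A non zero endomorphism $h$ of $F$ with $h\eta=\eta$ is onto. Hence $K$ is closed in $\PP(\mathrm{End}(F))$, and so it is compact.

\begin{prop}\label{compact}
If $\nu$ is ergodic, then $\eta$ is carried by one $K$-orbit. If $\kk$ is Archimedean, then $U/L$ is semisimple.
\end{prop}

\begin{proof}
Let $\varphi$ be a continuous $K$-invariant function on $\PP(F)$ and let $g\in T$. Almost surely, $p$ and $pg$ restrict to isomorphisms $F_\omega\to F$ sending $\nu_\omega$ to $\eta$. They therefore differ by an element of $K$, and $\varphi(pg\xi)=\varphi(p\xi)$ on $[F_\omega]$. Since $\nu=\E\nu_\omega$, this identity holds $\nu$-almost everywhere. If $\nu$ is ergodic, $\varphi\circ p$ is thus almost everywhere constant. Countably many such functions separate the $K$-orbits, which proves the first claim.

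Let $\kk$ be Archimedean. Choose an inner product on $F$ for which $K$ is represented by similarities. For $g\in T$, either $pg|_F=0$, or $pgp\in\QQ$ and $pg|_F$ preserves $\eta$. So the algebra $\mathcal B=\{pb|_F:b\in\A\}$ is spanned by similarities, and every $\mathcal B$-invariant subspace of $F$ has an invariant complement.

Let $J$ be the Jacobson radical of $\A$. Then $\mathcal N=\{pb|_F:b\in J\}$ is a nilpotent ideal of $\mathcal B$. Write $F=\mathcal NF\oplus F'$ with $F'$ invariant. Then $\mathcal NF'\subset F'\cap\mathcal NF=0$, so $\mathcal NF=\mathcal N^2F$, and by nilpotency $\mathcal NF=0$. Therefore $pJU=pJ\A F=pJF=0$. By Proposition \ref{absorbing}(3), the submodule $JU$ lies in $L$. Hence $U/L$ is semisimple.
\end{proof}

\subsection{A renewal estimate}

Put $\kappa(g)=\|\bigwedge^{r+1}g\|/\|g\|^{r+1}\in[0,1]$. This vanishes exactly when $g$ has rank at most $r$.

\begin{lemma}\label{renewal}
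\begin{enumerate}
\item There is $C$ such that $\sum_n\p(\kappa(R_n)\geq e^{-s})\leq C(1+s)$ for all $s\geq0$.
\item For every $c>0$ there is $C_c$ such that every $g\in T$ with $a(p,g)\geq c$ can be written
$$g=\Phi\,pg+\zeta,\qquad\Phi:F\to U,\qquad\|\Phi\|\leq C_c,\qquad\|\zeta\|\leq C_c\,\kappa(g)\|g\|.$$
\item If $\mu$ has a first moment on $U$, then $\lambda(L)<\lambda(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. The limit points have rank $r$, so $\kappa(R_n)\to0$ almost surely. Moreover
$$\kappa(gh)\leq\kappa(g)\,\kappa(h)\,a(g,h)^{-r-1}.$$
By Proposition \ref{norms}(1), there is thus $m$ such that, for every $g\in T$, with probability at least $1/2$ one has $\kappa(gR_n)\leq e^{-1}\kappa(g)$ for all $n\geq m$. For each integer $j\geq0$, Lemma \ref{counting} then applies to the events $\{e^{-j-1}<\kappa(R_n)\leq e^{-j}\}$. It remains to sum over $j\leq s$.

2. Rescale $g$ to have norm one. Let $q=pg$, and let $v$ be a right inverse of $q$ with $\|v\|\leq C_0/c$. Put $\Phi=gv$ and $\zeta=g(1-vq)$. The map $1-vq$ has bounded norm and takes its values in $\ker q$. So it is enough to bound $g$ on $\ker q$.

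Fix a basis $y_1,\dots,y_r$ of $F$. Let $\iota:\bigwedge^{r+1}U\to U$ be the contraction with the alternating form $(x_1,\dots,x_r)\mapsto\det(px_1,\dots,px_r)$, the determinant being taken in this basis. For $x\in\ker q$, we have $pgx=0$ and $pgvy_i=y_i$. Hence
$$\iota(gvy_1\wedge\dots\wedge gvy_r\wedge gx)=\pm gx,$$
and $\|gx\|\leq C_c\kappa(g)\|x\|$.

3. In item 2, $g$ and $\zeta$ agree on $L$. Since $\inf_na(p,R_n)>0$, we get $\|R_n\|_L/\|R_n\|=O(\kappa(R_n))$ almost surely. If $\lambda(L)=\lambda(U)$, then $\frac1n\log\kappa(R_n)\to0$. It follows that $s^{-1}\#\{n:\kappa(R_n)\geq e^{-s}\}\to\infty$ almost surely as $s\to\infty$. By Fatou's lemma, this contradicts item 1.
\end{proof}

\section{Stationary measures and minimal sets}\label{s:class}

Until the proofs of the corollaries, $\mu$ is connected. We often use that $L_n$ and $R_n$ have the same law, and that products of tight families are tight.

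\subsection{Growth on simple modules}

\begin{lemma}\label{simple}
Let $S$ be a simple module. The variables $\sup_n\|L_n\|_S\|v\|/\|L_nv\|$ form a tight family when $v$ runs over the non zero vectors of $S$, or over the non zero endomorphisms of $S$.
\end{lemma}

\begin{proof}
The law of the transpose of $X_1$ on $S^*$ is connected and irreducible. By Lemma \ref{classical}(1), it has a non degenerate stationary measure on $\PP(S^*)$. Its right random walk is $L_n^t=X_1^t\cdots X_n^t$. Apply Proposition \ref{norms}(1) to it.
\end{proof}

\begin{lemma}\label{comparison}
Let $S,S'$ be simple modules such that $(\|L_n\|_{S'}/\|L_n\|_S)$ is tight. Either $\|g\|_{S'}\asymp\|g\|_S$, or this ratio tends to $0$ in probability along a subsequence.
\end{lemma}

\begin{proof}
Fix non zero $x\in S$ and $x'\in S'$. Let $\rho$ be a weak limit of Ces\`aro means of the laws of $L_n[x+x']$ in $\PP(S\oplus S')$.

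Suppose that $\rho$ charges the invariant set $\PP(S\oplus S')\setminus([S]\cup[S'])$. Then this set carries an ergodic stationary measure, whose span has both $S$ and $S'$ as quotients. Lemma \ref{classical}(1) and Proposition \ref{norms}(3) give $\|g\|_{S'}\asymp\|g\|_S$.

Otherwise, put $Z_n=\|L_nx'\|/\|L_nx\|$. For every $j\geq1$ we have $\liminf_n\p(1/j\leq Z_n\leq j)=0$. By Lemma \ref{simple}, the quotient of $Z_n$ by $\|L_n\|_{S'}/\|L_n\|_S$ is tight, and so is its inverse. Hence $(Z_n)$ is tight, and both ratios tend to $0$ in probability along a subsequence.
\end{proof}

\subsection{Growth on a stratum}

Fix $S$ with $O_S\neq\emptyset$.

\begin{lemma}\label{socle}
Every simple submodule $S'$ of $E_S$ satisfies $\|g\|_{S'}\asymp\|g\|_S$.
\end{lemma}

\begin{proof}
Write $S'=W/\LL_S$, and put $Y_E(g)=\|g\|_E/\|g\|_S$ for a module $E$. If the claim fails, Lemma \ref{comparison} shows that $Y_{S'}(L_m)\to0$ in probability along a subsequence. For large $n$, let $m$ be the largest index of this subsequence with $m\leq n/2$. Put $h=L_m$ and $g=X_n\cdots X_{m+1}$. Multiplication of block triangular matrices gives
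$$\|gh\|_W\leq C\big(\|g\|_{\LL_S}\|h\|_W+\|g\|_W\|h\|_{S'}\big).$$
Therefore
$$Y_W(L_n)\leq C\,\frac{\|g\|_S\|h\|_S}{\|gh\|_S}\,\big(Y_{\LL_S}(g)\,Y_W(h)+Y_W(g)\,Y_{S'}(h)\big).$$
The fraction is tight by Lemma \ref{simple}, since $g$ and $h$ are independent. The variables $Y_W(g)$ and $Y_W(h)$ are tight, since $W\subset\UU_S$. Finally, $Y_{\LL_S}(g)$ and $Y_{S'}(h)$ tend to $0$ in probability. So $Y_W(L_n)\to0$ in probability, which contradicts the maximality of $\LL_S$.
\end{proof}

\begin{prop}\label{lower}
For every non zero $x\in E_S$, the sequence $(\|L_n\|_S/\|L_nx\|)$ is tight.
\end{prop}

\begin{proof}
Put
$$u_\epsilon(x)=\limsup_n\p\big(\|L_nx\|\leq\epsilon\|L_n\|_S\big),\qquad u(x)=\lim_{\epsilon\to0}u_\epsilon(x).$$
Then $u$ is a function on $\PP(E_S)$, and we must show that it vanishes. We have
$$u(y)\leq u_{2\epsilon}(x)+\sup_n\p\big(\|x-y\|\,\|L_n\|_{E_S}>\epsilon\|L_n\|_S\big).$$
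By the definition of $\UU_S$, the last term tends to $0$ as $y\to x$. Hence $u$ is upper semicontinuous. Conditioning on $X_1$ and using the reverse Fatou lemma, we get $u_\epsilon(x)\leq\int u_{\epsilon\|g\|_S}(gx)\,d\mu(g)$. Thus $u(x)\leq\int u(gx)\,d\mu(g)$. It follows that the set where $u$ attains its maximum is non empty, closed and $T$-invariant. It therefore carries an ergodic stationary measure $\nu$.

Let $U\subset E_S$ be the span of $\Supp(\nu)$, and let $S''$ be a simple quotient of $U$. By non degeneracy, there is $[x]\in\Supp(\nu)$ such that the image $x''$ of $x$ in $S''$ is not zero. Since $U$ contains a simple submodule, Lemma \ref{socle} gives $\|g\|_S\leq C\|g\|_U$ on $T$. Hence
$$\frac{\|L_n\|_S}{\|L_nx\|}\leq C\,\frac{\|L_n\|_U}{\|L_n\|_{S''}}\cdot\frac{\|L_n\|_{S''}}{\|L_nx''\|}.$$
The first factor is tight by Proposition \ref{norms}(2) and (3), and the second by Lemma \ref{simple}. So $\max u=u(x)=0$.
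\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{structure}}

\begin{proof}[Proof of Theorem \ref{structure}]
By Lemma \ref{classical}(1), Section \ref{s:nondeg} applies to $U$. Let $L$ be the submodule defined there. By Proposition \ref{norms}(3), $S$ is a quotient of $U/L$ and b) holds. Together with Proposition \ref{norms}(2), this gives the almost sure statements of a). They imply $U\subset\UU_S$ and $L\subset\LL_S$. By b), no larger submodule of $U$ lies in $\LL_S$. So $L=U\cap\LL_S$, and $\nu(O_S)=1$ by non degeneracy.

Since $\nu_\omega=(p|_{F_\omega})^{-1}\eta$, Proposition \ref{compact} gives c). It also gives d), because $L$ is contained in every maximal submodule.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
a) If $[x]\in O_S$, then $\|L_nx\|/\|L_n\|_S$ is tight by definition, and its inverse is tight by Proposition \ref{lower}. So if $O_S$ meets $O_{S'}$, the ratio $\|L_n\|_S/\|L_n\|_{S'}$ and its inverse are tight. Then $\UU_S=\UU_{S'}$ and $\LL_S=\LL_{S'}$. The second claim is in Theorem \ref{structure} a).

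We now record three properties of a stratum. Let $[x]\in O_S$ and let $\bar x$ be the image of $x$ in $E_S$. By Proposition \ref{lower}, the sequence $M_n=\|L_n\|_{\UU_S}/\|L_n\bar x\|$ is tight. We apply \eqref{dist}.
\begin{itemize}
\item[(P1)] The laws of $L_n[x]$ form a tight family of measures on $O_S$. This is clear if $\LL_S=\{0\}$, and otherwise $\delta(L_n[x],[\LL_S])\geq(M_n\|x\|)^{-1}$.
\item[(P2)] For $\varphi$ Lipschitz, the functions $\xi\mapsto\E\varphi(L_n\xi)$ are equicontinuous at every point of $O_S$. Indeed $\delta(L_n[x],L_n[y])\leq M_n\|x-y\|$. The same holds on $\PP(E_S)$, for the same reason.
\item[(P3)] If $x-y\in\LL_S$, then $\delta(L_n[x],L_n[y])\leq\|x-y\|\,\|L_n\|_{\LL_S}/\|L_n\bar x\|$, which tends to $0$ in probability.
\end{itemize}

b) Let $\sigma:\PP(E_S)\to O_S$ be the section given by a linear complement of $\LL_S$ in $\UU_S$. Let $\bar\nu$ be stationary on $\PP(E_S)$. By (P1) and dominated convergence, the measures $\mu^{*n}*(\sigma\bar\nu)$ are tight on $O_S$. Each of them projects to $\bar\nu$, so any limit of their Ces\`aro means is a stationary lift of $\bar\nu$. If $\nu$ is any stationary lift and $\varphi$ is Lipschitz, (P3) gives
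$$\int\varphi\,d\nu=\lim_n\int\E\varphi(L_n\xi)\,d\nu(\xi)=\lim_n\int\E\varphi(L_n\sigma(\bar\xi))\,d\bar\nu(\bar\xi).$$
So the lift is unique.

c) Let $Y$ be $O_S$ or $\PP(E_S)$. Let $\nu$ be ergodic, with support $M$ in $Y$. For $\varphi$ Lipschitz, put $\varphi_n(\xi)=\frac1n\sum_{j<n}\E\varphi(L_j\xi)$. By the ergodic theorem, $\varphi_n\to\int\varphi\,d\nu$ almost everywhere, and by (P2) everywhere on $M$. Hence $\nu$ is the only stationary measure on $M$. By (P1) or by compactness, every non empty closed invariant subset of $Y$ carries a stationary measure, and so an ergodic one. It follows that $M$ is minimal, and that every minimal subset is the support of an ergodic measure.

d) On the compact space $\PP(E_S)$, the sequence $(\varphi_n)$ is relatively compact for the uniform norm, by (P2). By the mean ergodic theorem of Yosida and Kakutani, it converges. So the Ces\`aro means starting from the projection of $\xi$ converge. By (P1) and b), those starting from $\xi$ converge to the unique lift of the limit.
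\end{proof}

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{support}]
By Lemma \ref{induction}, the two measures are the averages over two orbits $\{\nu_i\}$ and $\{\nu_j'\}$ of ergodic $\mu_0$-stationary measures. We may assume that $\nu_1$ has a span of maximal dimension among all of them. Some $\Supp(\nu'_j)$ has positive $\nu_1$-measure, hence full measure by ergodicity. By maximality, $\nu_1$ and $\nu_j'$ have the same span. By Theorem \ref{structure} a), they are carried by the same stratum of $\mu_0$. Theorem \ref{main} c) gives $\nu_1=\nu'_j$, so the two orbits coincide. For the last claim, note that every stationary measure on a minimal subset has full support in it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{homogeneous}]
We use \cite[Theorem 1.7]{BQ}, in the form given in \cite[Proposition A.6]{BB}. For a Zariski dense probability measure on a real reductive linear group, it says that every ergodic stationary measure on the projective space is carried by a compact orbit, and that every compact orbit carries exactly one stationary measure.

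Assume first that $\mu$ is connected. By Chevalley's theorem, $H/Q$ is an orbit in the projective space of a module. Let $\nu,\nu'$ be ergodic stationary measures on this orbit. Their spans are submodules, so both equal the span $U$ of the orbit. Take $S$ and $L$ as in Theorem \ref{structure}. As $U/L$ is semisimple, the Zariski closure of the image of $H$ in $\GL(U/L)$ is reductive. The projections of $\nu$ and $\nu'$ to $\PP(U/L)\subset\PP(E_S)$ are ergodic and are carried by the same orbit. So they agree, and $\nu=\nu'$ by Theorem \ref{main} b).

In general, $H$ permutes transitively the finitely many $H^0$-orbits in $H/Q$. A stationary measure gives them equal masses, and its normalized restrictions to them are $\mu_0$-stationary. So it is unique.

The last claim follows the construction of the algebraic hull in \cite{Z}. By noetherianity, there is a minimal Zariski closed subgroup $Q_\mu$ such that $H/Q_\mu$ carries a stationary measure. Suppose that $H/Q$ carries one too. The Ces\`aro means starting from the product measure have fixed marginals, so they are tight. Hence $H/Q_\mu\times H/Q$ carries an ergodic stationary measure. Orbits of real algebraic actions are locally closed, so this measure is carried by one orbit, which has the form $H/(Q_\mu\cap gQg^{-1})$. By minimality, $Q_\mu\subset gQg^{-1}$. The converse implication is clear, and uniqueness up to conjugacy follows. Finally, some orbit in the compact variety of full flags of $V$ carries a stationary measure, so $Q_\mu$ fixes a flag.
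\end{proof}

\begin{proof}[Proof of Corollary \ref{firstmoment}]
Let $\nu$ be ergodic, with span $U$. By Theorem \ref{structure} a), $\|R_n\|_U$ almost surely grows at most exponentially. So does $|\det(R_n|_U)|^{-1}$, since the determinant is the product of those on the composition factors. Hence the same is true of $\|R_n^{-1}\|_U$, and of $\|X_n^{\pm1}\|_U$ because $X_n=R_{n-1}^{-1}R_n$. By the Borel--Cantelli lemma, $\mu$ has a first moment on $U$. So $\nu$ is carried by one of the sets $[V_i]\setminus[V_{i+1}]$.

Now let $\bar\nu$ be ergodic on $\PP(V_i/V_{i+1})$. All the non zero submodules of $V_i/V_{i+1}$ have exponent $\beta_i$. By Lemma \ref{renewal}(3), the submodule $L$ attached to $\bar\nu$ is zero. So the whole support of $\bar\nu$ lies in a stratum. By Theorem \ref{main} c), it is minimal and carries no other stationary measure. Conversely, every minimal subset is the support of an ergodic measure.

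It remains to show that $\bar\nu$ has a unique lift. Over $\R$ this is \cite[Theorem 1.1]{AS1}; here is a proof for any field. Uniqueness follows as in Theorem \ref{main} b), since $\lambda(V_{i+1})<\beta_i$ gives (P3). For existence, identify $V_i/V_{i+1}$ with a complement of $V_{i+1}$. Take a two-sided stationary version $(X_j,\xi_j)_{j\in\Z}$ of the chain, with $\xi_j=X_j\xi_{j-1}$ of law $\bar\nu$. Write $X_j|_{V_i}=\left(\begin{smallmatrix}A_j&B_j\\0&D_j\end{smallmatrix}\right)$ and choose non zero $v_j\in\xi_j$ with $v_j=D_jv_{j-1}$. By Birkhoff's theorem, $\frac1j\log\|v_{-j}\|\to-\beta_i$. Since $\lambda(V_{i+1})<\beta_i$ and $\log^+\|B_{-j}\|=o(j)$, the series
$$t=\sum_{j\geq0}A_0\cdots A_{-j+1}B_{-j}v_{-j-1}$$
converges almost surely. The point $[t+v_0]$ depends only on the past, and shifting the sequence replaces it by $X_1[t+v_0]$. Its law is therefore a stationary lift of $\bar\nu$. This lift is ergodic because it is unique.
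\end{proof}

\section{Regularity of the stationary measures}\label{s:reg}

We are in the setting of Theorem \ref{regularity}. We use the notation of Section \ref{s:nondeg} and write $N=N_U$. Since $\nu=\E\nu_\omega$, there are two things to estimate: the regularity of $\eta$, and how close $F_\omega$ comes to lying in a given hyperplane.

\subsection{Orbits of compact groups}

\begin{lemma}\label{fiber}
There are $C,\beta>0$ such that $\eta\{[y]:|u(y)|\leq\epsilon\|u\|\|y\|\}\leq C\epsilon^\beta$ for all $u\in F^*\setminus\{0\}$ and $\epsilon>0$.
\end{lemma}

\begin{proof}
This is trivial if $r=1$, which is the case when $\nu$ is a $\mu$-boundary. So let $r\geq2$ and let $\kk$ be a finite extension of $\kk_0=\R$ or $\mathbb Q_\ell$. By Cartan's closed subgroup theorem, $K$ is an analytic group over $\kk_0$. By Proposition \ref{compact}, $\eta$ is the image of its Haar measure under an orbit map. As $\eta$ has no atom, $\dim K\geq1$.

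Fix a point of $K$ and a form $u_0$ of norm one. Take analytic coordinates $t=(t_1,\dots,t_m)$ centered at this point, and an analytic lift $y(t)\in F\setminus\{0\}$ of the orbit map. Locally, the Haar measures of $K$ and $\kk_0^m$ are comparable. Since $\eta$ is non degenerate, the germ of $u_0(y(t))$ is not zero. So, for some $\kk_0$-linear form $\chi$ on $\kk$ and after a linear change of coordinates, the germ of $\chi(u_0(y(t_1,0,\dots,0)))$ is not zero.

By the Weierstrass preparation theorem, for $(u,t)$ near $(u_0,0)$ the function $\chi(u(y(t)))$ is the product of a function bounded away from zero and a monic polynomial in $t_1$. This polynomial has a fixed degree $j$, and its coefficients depend on $u,t_2,\dots,t_m$. For $\epsilon<1$, the set of $t_1$ where its absolute value is at most $\epsilon$ is empty if $j=0$. Otherwise, factoring over an algebraic closure shows that it is covered by $j$ sets of diameter at most $2\epsilon^{1/j}$. Fubini's theorem gives the estimate locally. We conclude by compactness of $K$ and of the unit sphere of $F^*$.
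\end{proof}

\subsection{The effect of one large step}

By Proposition \ref{norms}(1), we can fix $c\in(0,1)$ such that
\begin{equation}\label{choice}
\p\big(\inf_na(u,R_n)\geq c\big)\geq3/4\qquad\text{for }u=p\text{ and for all }u\in U^*\setminus\{0\}.
\end{equation}
Put $w(t)=1+t$ under assumption (i), and $w(t)=1$ under assumption (ii). In both cases, $\int w(N)\psi(N)\,d\mu<\infty$.

\begin{lemma}\label{step}
There are $\epsilon\in(0,1)$ and $C$ such that, for all $f\in U^*\setminus\{0\}$ and $h\in T$,
$$\sum_{n\geq0}\p\big(a(f,R_n)\geq c,\ a(p,R_n)\geq c,\ a(f,R_nh)<\epsilon\big)\leq C\,w(N(h)).$$
\end{lemma}

\begin{proof}
\emph{Case (i).} Let $g\in T$ satisfy $a(f,g)\geq c$ and $a(p,g)\geq c$, and rescale so that $\|f\|=\|g\|=1$. Put $q=pg$ and $\theta=\kappa(g)e^{N(h)}$. Write $g=\Phi q+\zeta$ as in Lemma \ref{renewal}(2). Since $\|qh\|\geq c\,e^{-N(h)}\|h\|$, we have $\|\zeta h\|\leq C\theta\|qh\|$. Also $\|f\Phi\|\geq\|f\Phi q\|\geq c-C\theta$. Applying \eqref{conformal} to $f\Phi$ and $qh\in\QQ$, we get
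$$\|fgh\|\geq\big(C_0^{-1}(c-C\theta)-C\theta\big)\|qh\|,\qquad\|gh\|\leq C(1+\theta)\|qh\|.$$
So there is $\epsilon>0$ such that $\theta\leq\epsilon$ implies $a(f,gh)\geq\epsilon$. The event in the statement thus forces $\kappa(R_n)>\epsilon e^{-N(h)}$, and Lemma \ref{renewal}(1) concludes.

\emph{Case (ii).} Here we count along the left random walk. As $L=\{0\}$, we have $\|g\|\asymp\|g\|_S$. So Lemma \ref{simple} gives $c'>0$ with
$$\p\big(\inf_na(L_n,g)\geq c'\big)\geq7/8\qquad(g\in T).$$
We claim that there is $\epsilon>0$ such that, for all $\gamma,g\in T$ and $f\neq0$,
\begin{equation}\label{shield}
\kappa(\gamma)\leq\epsilon,\quad a(\gamma,g)\geq c',\quad a(f,\gamma)\geq cc'\quad\Longrightarrow\quad a(f,\gamma g)\geq\epsilon.
\end{equation}
Otherwise, normalizing and passing to a limit gives $f\in U^*$ and $\gamma,g\in\CC$ such that $\gamma$ has rank at most $r$, $\gamma g\neq0$, $f\gamma\neq0$ and $f\gamma g=0$. Since $\ker p$ contains no non zero submodule, $pb\gamma g\neq0$ for some $b\in T$. This map belongs to $\QQ$, so $\gamma g$ has rank at least $r$. Then $\gamma g$ and $\gamma$ have the same image, a contradiction.

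By Lemma \ref{renewal}(1) and the Borel--Cantelli lemma, $\kappa(L_n)\to0$ almost surely. Choose $m$ with $\p(\sup_{n\geq m}\kappa(L_n)\leq\epsilon)\geq3/4$, and let
$$B_n=\{a(f,L_n)\geq c,\ a(f,L_nh)<\epsilon\}.$$
Given $X_1,\dots,X_n$, with probability at least $1/2$ all the products $\gamma=X_j\cdots X_{n+1}$ with $j\geq n+m$ satisfy
$$\kappa(\gamma)\leq\epsilon,\qquad a(\gamma,L_n)\geq c',\qquad a(\gamma,L_nh)\geq c'.$$
For such $j$, the inequality $a(f,L_j)\geq c$ implies $a(f,\gamma)\geq cc'$, and then \eqref{shield} gives $a(f,L_jh)\geq\epsilon$. So $B_j$ does not occur. By Lemma \ref{counting}, $\sum_n\p(B_n)\leq2m$. This proves the lemma, as $L_n$ and $R_n$ have the same law.
\end{proof}

\subsection{Proof of the regularity}

For $f\in U^*\setminus\{0\}$, put $\Delta(f)=\sup_n|\log a(f,R_n)|$.

\begin{prop}\label{ladder}
There is $\alpha>0$ such that $\sup_f\E\,\psi(\alpha\Delta(f))<\infty$.
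\end{prop}

\begin{proof}
The following inequalities are immediate from the definition of $a$:
\begin{equation}\label{cocycle}
a(f,gh)\geq a(f,g)\,e^{-N(h)},\qquad a(f,gh)\geq a(f,g)\,a(fg,h).
\end{equation}
Put $b=|\log c|$. Let $\sigma$ be the first time $n\geq1$ at which $a(f,R_n)<c$ or $a(p,R_n)<c$. By \eqref{choice}, $\p(\sigma<\infty)\leq1/2$. On $\{\sigma<\infty\}$, let $D=|\log a(f,R_\sigma)|$. By \eqref{cocycle}, $D\leq b+N(X_\sigma)$.

Take $\epsilon$ from Lemma \ref{step} and $t\geq|\log\epsilon|$. If $\sigma=n+1$ and $D>t$, then $N(X_{n+1})>t-b$, and the event of that lemma occurs at time $n$ with $h=X_{n+1}$. As $X_{n+1}$ is independent of $R_n$, summing over $n$ gives, for $0<\alpha\leq1$,
$$\E\big[\psi(\alpha D)\mathbf 1_{\sigma<\infty}\big]\leq\tfrac12\psi(\alpha t)+C\psi(b)\int_{\{N>t-b\}}w(N)\psi(N)\,d\mu.$$
Choose first $t$ and then $\alpha$, independently of $f$, so that the right side is at most $3/4$.

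If $\sigma=\infty$, then $\Delta(f)\leq b$. Otherwise \eqref{cocycle} gives $\Delta(f)\leq\max(b,D+\Delta')$, where $\Delta'$ is the variable $\Delta$ for the form $fR_\sigma$ and the increments after time $\sigma$. For $M>0$, put $I_M=\sup_f\E\,\psi(\alpha\min(\Delta(f),M))<\infty$. The strong Markov property and the submultiplicativity of $\psi$ give
$$I_M\leq\psi(b)+\tfrac34I_M.$$
Hence $I_M\leq4\psi(b)$, and we let $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{regularity}]
Let $\|f\|=1$. Almost surely $\nu_\omega=\Phi\eta$, where $\Phi=(p|_{F_\omega})^{-1}$. Let $\pi$ be a limit point of $(R_n)$. Then $\pi=\Phi\,p\pi$ with $p\pi\in\QQ$, and \eqref{conformal} gives
$$\|f\Phi\|\,\|p\pi\|\geq\|f\pi\|\geq e^{-\Delta(f)}\|\pi\|\geq C_0^{-1}e^{-\Delta(f)}\|\Phi\|\,\|p\pi\|.$$
So, with $u=f\Phi$, every non zero $y\in F$ satisfies
$$\delta([\Phi y],[\ker f])\geq C_0^{-1}e^{-\Delta(f)}\,\frac{|u(y)|}{\|u\|\,\|y\|}.$$
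Since $\psi(t)\leq\psi(1)^{t+1}$, Lemma \ref{fiber} shows that, for small $\alpha$,
$$\int\psi\big(\alpha|\log\delta(\xi,[\ker f])|\big)\,d\nu_\omega(\xi)\leq C\,\psi(\alpha\Delta(f)),$$
with $C$ independent of $f$ and $\omega$. Take expectations and apply Proposition \ref{ladder}. Finally, if $U$ is semisimple, then $L=\{0\}$ by Proposition \ref{norms}(3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{holder}]
Let $\mu$ be connected. Theorem \ref{regularity} with an exponential gauge, together with Markov's inequality, gives item 2 for $m=1$. For general $m$, apply this to the image of $\nu$ under $[x]\mapsto[x^{\otimes m}]$. This image is an ergodic stationary measure on $\PP(V^{\otimes m})$, the exponential moment is preserved, and $f$ becomes a linear form.

For item 1, Lemma \ref{induction} reduces the claim to the connected case. If $\nu$ has no atom, then $\dim U\geq2$. The intersection of $[U]$ with a ball of radius $\epsilon$ then lies within distance $2\epsilon$ of a hyperplane of $[U]$, and the case $m=1$ of item 2 applies.
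\end{proof}

\end{document}
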